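\documentclass[reqno,12pt]{amsproc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{corollary}{\bf Corollary}
\newtheorem{prop}{\bf Proposition}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{The Lifshitz law for the three-dimensional\\ Ising model at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time $\tau_d(L)$ that the zero-temperature stochastic Ising model on $\Z^d$ needs to erase a cube of minus spins of side $2L+1$. The Lifshitz law predicts that it is of order $L^2$. For $d=3$, Caputo, Martinelli, Simenhaus and Toninelli confirmed this up to logarithmic factors and asked how to remove them. We remove both, showing that $cL^2\leq\tau_3(L)\leq CL^2$ with high probability. Our lower bound holds in every dimension, which also answers a question of Lacoin.
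\end{abstract}
\maketitle

\section{Introduction}

Let $d\geq2$, and let every site of $\Z^d$ carry a plus or a minus spin. In {\it the zero-temperature stochastic Ising model}, the sites have independent Poisson clocks of rate one. When its clock rings, a site tosses a fair coin and takes the sign of the majority of its $2d$ neighbours, or the sign of the coin in case of a tie. We start with minus spins on $\Lambda_L:=\{-L,\dots,L\}^d$ and plus spins elsewhere, so that the spins outside $\Lambda_L$ never change. By $\tau_d(L)$ we denote the first time at which all spins are plus.

Near a vertex of $\Lambda_L$, the minus spins form {\it a lower set}, that is, a set which together with $x$ contains all the points that are coordinatewise smaller. The erosion of a corner of the droplet is thus a symmetric random walk on $(d-1)$-dimensional partitions.

\subsection{Three-dimensional droplets.} In 1962, Lifshitz \cite{Lif} argued that the boundary between two coexisting phases moves by mean curvature. This leads to the prediction, known as {\it the Lifshitz law}, that $\tau_d(L)$ is of order $L^2$. In the plane, the upper bound was proved by Fontes, Schonmann and Sidoravicius \cite{FSS} and the lower one in \cite{CMST}. Later, Lacoin, Simenhaus and Toninelli \cite{LST} found the asymptotics of $\tau_2(L)$.

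For $d=3$, Caputo, Martinelli, Simenhaus and Toninelli \cite[Th. 1]{CMST} proved that, with high probability,
\begin{align*}
\frac{L^2}{C\log L}\leq\tau_3(L)\leq CL^2(\log L)^C.
\end{align*}
They posed the removal of the two logarithmic corrections as an open problem \cite[Section 3]{CMST}. Related mixing time bounds for single-flip dynamics of lozenge tilings also lose an unbounded factor; see \cite{CMT} for planar boundary conditions, and the recent bound $N^{2+o(1)}$ of Aggarwal and Toninelli \cite{AT} for the hexagon. At a fixed low temperature, polynomial mixing in the plane has been obtained only lately, by Ganguly and Gheissari \cite{GG}.

Our main result settles the problem from \cite{CMST}.

\begin{theorem}\label{three} There are constants $c,C>0$ such that, for all sufficiently large $L$,
\begin{align*}
\P\big(cL^2\leq\tau_3(L)\leq CL^2\big)\geq1-\exp\big(-L^{1/200}\big).
\end{align*}
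\end{theorem}

Let $T_{\rm mix}(\varepsilon)$ be the total variation mixing time of the heat-bath dynamics in $\Lambda_L\subset\Z^3$ with plus boundary condition at inverse temperature $\beta$. Put $t_L(\varepsilon):=\inf\{t:\P(\tau_3(L)>t)\leq\varepsilon\}$. By \cite[Lemma 1]{CMST}, since $t_L(\varepsilon)$ is polynomially bounded, we have $T_{\rm mix}(\varepsilon+\varepsilon')\leq t_L(\varepsilon)\leq T_{\rm mix}(\varepsilon-\varepsilon')$ for fixed $\varepsilon,\varepsilon'>0$, large $L$, and $\beta\geq C\log L$ with $C$ large. Hence Theorem \ref{three} has the following consequence.

\begin{corollary} If $C$ is sufficiently large, then for every fixed $\varepsilon\in(0,1)$ the mixing time $T_{\rm mix}(\varepsilon)$ is of order $L^2$, uniformly in $\beta\in[C\log L,\infty]$.
\end{corollary}

\subsection{Droplets in higher dimensions.} For $d\geq4$, Lacoin \cite{Lac} showed that $\tau_d(L)\leq L^2(\log L)^{C}$ with high probability. The exact computations used for $d\leq3$ are not available here. He recorded only the lower bound $cL$ and asked for an improvement. We obtain the predicted order.

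\begin{theorem}\label{all} For every $d\geq2$, there is $c=c(d)>0$ such that, for all sufficiently large $L$,
\begin{align*}
\P\big(\tau_d(L)\geq cL^2\big)\geq1-e^{-c\sqrt L}.
\end{align*}
\end{theorem}

We do not remove the logarithms from Lacoin's upper bound for $d\geq4$.

Our starting point is Oganesyan's approach \cite{O} to counting lower sets. It rests on the fact that only $O(n^{1-1/d})$ of the $n$ cubes of a lower set are {\it available}, that is, can be taken out. Together with a decomposition into slices, this bounds the logarithm of the number of lower sets by the same quantity (the order itself was known from \cite{BPA}). We give these two bounds a dynamical meaning. The first limits the rate at which the volume changes, and the second limits the cost of starting out of equilibrium. In a box of side $L$ both are $O(L^{d-1})$, and reversibility then allows only $O(\sqrt t\,L^{d-1})$ cubes to be eroded in time $t$. Applying this in boxes of many shapes gives Theorem \ref{all}.

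For the upper bound we again slice the lower set and compare an entropy cost with a rate. A bump of height $u$ and width $\ell$ has equilibrium probability at least $e^{-Cu^2}$, while the available cubes destroy it at rate at least $cu^2/\ell^2$. The second estimate uses the linear drift identity of Luby, Randall and Sinclair \cite{LRS} and Wilson \cite{W}, whose long moves we split into single flips in the spirit of \cite{RT}. The passage from mesoscopic caps to the whole droplet follows the scheme of \cite{CMST}. The new ingredient there is Proposition \ref{local}, which lowers a cap in time $O(\ell^2)$, with high probability, without waiting for the dynamics to mix.

Section \ref{sec3} contains the proof of the upper bound in Theorem \ref{three}. In Section \ref{secd} we prove Theorem \ref{all}, which includes the lower bound in Theorem \ref{three}.

\section{Droplets in dimension three}\label{sec3}

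The letters $c$ and $C$ denote positive constants that depend at most on $d$ and may change from line to line. We begin with an estimate needed in both sections. It is an exponential form of the forward--backward martingale argument of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{speed} Let $(X_t)$ be a stationary reversible Markov chain on a finite set. Suppose that a function $F$ changes by at most $1$ in each jump, and that from every state the total rate of the jumps changing $F$ is at most $G$, where $G\geq1$. Then, for $T\geq1$ and $0<z\leq TG$,
\begin{align*}
\P\Big(\sup_{t\leq T}|F(X_t)-F(X_0)|\geq z\Big)\leq11\,TG\exp\Big(-\frac{z^2}{8TG}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the generator. Put $\Delta_t:=F(X_t)-F(X_0)$ and $V_\lambda:=e^{-\lambda F}\mathcal Le^{\lambda F}$. The process $\exp(\lambda\Delta_t-\int_0^tV_\lambda(X_s)ds)$ is a martingale with mean one. Reversing time in the same statement for $-\lambda$, we see that $\exp(\lambda\Delta_t-\int_0^tV_{-\lambda}(X_s)ds)$ also has mean one. For $|\lambda|\leq1$, we have $(V_\lambda+V_{-\lambda})/2\leq G(\cosh\lambda-1)\leq G\lambda^2$. The Cauchy--Schwarz inequality therefore gives $\E e^{\lambda\Delta_t}\leq e^{\lambda^2tG}$. Taking $\lambda=\pm z/(4TG)$, we get
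\begin{align*}
\P(|\Delta_t|\geq z)\leq2e^{-z^2/(8TG)},\qquad t\leq2T.
\end{align*}
Once $|\Delta_t|$ reaches $z$, it stays unchanged for time $1/G$ with probability at least $1/e$. So the probability in the lemma is at most $eG\int_0^{2T}\P(|\Delta_t|\geq z)\,dt$.
\end{proof}

We describe three-dimensional lower sets by their height functions.

{\bf Definition.} A function $h:\Z^2\to\Z$ is {\it a surface} if, for all $j$ and $y$,
\begin{align}\label{surf}
h(j,y)\leq h(j+1,y)\leq h(j,y-1)\leq h(j,y)+1.
\end{align}
In {\it the surface dynamics}, every $v\in\Z^2$ has an up-clock and a down-clock of rate $1/2$. At a ring, $h(v)$ is raised or lowered by one, provided that the result is a surface.

Condition \eqref{surf} says that $D(h):=\{x\in\Z^3:x_3\leq h(x_1-x_2,x_1-x_3)\}$ is a lower set. If the minus spins form a lower set, then ties occur exactly at its maximal points and at the minimal points of its complement, and all other spins agree with a strict majority of their neighbours. Hence $D(h_t)$ has the law of the set of minus spins in the Ising model started from $D(h_0)$.

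Both dynamics are monotone. In particular, suppose that $h\leq h'$ at $v$ and at its six neighbours $v\pm(1,0)$, $v\pm(0,1)$, $v\pm(1,1)$. Then $h(v)\leq h'(v)$ still holds after a common ring at $v$.

\begin{prop}\label{local} There are $\delta\in(0,1/5]$ and $C_0>0$ such that the following holds for all sufficiently large integers $\ell$ and all $u\in[\ell^{1/30},\ell^{1/20}]$. Let $v_0\in\Z^2$ and $\square:=v_0+[-\ell,\ell]^2$. Let $\pi$ be an affine function whose gradient is within distance $\delta$ of $(1/3,-2/3)$. Then there is a deterministic $t^*\in[0,C_0\ell^2]$ such that, for the surface dynamics and any $t\geq0$, the event
\begin{align*}
\big\{h_t\leq\pi\ \text{on}\ \square\big\}\cap\big\{h_s\leq\pi-30u\ \text{on}\ \partial\square\ \text{for all}\ s\in[t,t+t^*]\big\}\cap\big\{h_{t+t^*}(v_0)>\pi(v_0)-15u\big\}
\end{align*}
has probability at most $e^{-\sqrt u}$.
\end{prop}

We will prove this by a comparison with a dynamics on a cylinder. Let $(a,-b)$ be the gradient of $\pi$. Put $q:=\lceil u^{5/4}\rceil$, choose a multiple $n\in[4\ell,5\ell]$ of $q$ and an odd $N$ with $|N-bn|\leq1$, and set $\rho:=N/n$. For small $\delta$ we have $1/2\leq\rho\leq3/4$.

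{\it A cylindrical surface} is an integer function $g$ on $\{|j|\leq2\ell\}\times\Z$ that satisfies $g(j,y+n)=g(j,y)-N$ and all those inequalities in \eqref{surf} whose terms are defined. We call $g(j,\cdot)$ its $j$th {\it column}, and write
\begin{gather*}
\hat g(j,y):=g(j,y)-aj+\rho y,\qquad m_j:=\frac1n\sum_{y=1}^n\hat g(j,y),\\
\omega_j:=\{y\in\Z/n\Z:\ g(j,y)-g(j,y+1)=1\}.
\end{gather*}
The function $\hat g$ is $n$-periodic in $y$, and $\omega_j$ is a set of $N$ particles. By \eqref{surf}, the set $\omega_{j+1}$ is obtained from $\omega_j$ by moving some particles one step forward without collisions. The difference $g(j+1,y)-g(j,y)$ is the indicator of a move from $y-1$ to $y$, so the number of moved particles is
\begin{align*}
k_j=an+n(m_{j+1}-m_j).
\end{align*}
The trajectories of the particles are the boundaries of the slices $x_3={\rm const}$ of the lower set. In {\it the cylinder dynamics}, the end columns $j=\pm2\ell$ are frozen, and the other points, taken modulo $n$ in $y$, have up- and down-clocks as before.

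The next lemma is the classical free-fermion description of nonintersecting paths on a circle (compare \cite{Ke,MOW}).

\begin{lemma}\label{measure} If $\delta$ is small enough, there is a probability measure $\mu$ on the cylindrical surfaces with $m_{-2\ell}\in[0,1)$ that has the following properties.

(a) The mass $\mu(g)$ depends only on the end columns of $g$. In particular, $\mu$ is reversible for the cylinder dynamics.

(b) The $k_j$ are independent and identically distributed with mean $an$. The function $\varphi(\eta):=\log\E e^{\eta k_j}$ satisfies $cn\leq\varphi''(\eta)\leq Cn$ for $|\eta|\leq c$.

(c) Given the whole sequence $(k_j)$, each $\omega_j$ is a determinantal process with the projection kernel $\mathsf K(y,y')=n^{-1}\sum_{|p|<N/2}e^{2\pi ip(y-y')/n}$.
\end{lemma}

\begin{proof}
Let $A_k(\omega,\omega')$ be the number of ways to obtain $\omega'$ from $\omega$ by moving exactly $k$ particles, and let $S$ be the cyclic shift on $\mathbb C^n$. Then $\sum_ks^kA_k$ is, up to transposition, the matrix of $\bigwedge^N(I+sS)$. No signs appear, because a cycle of odd length $N$ is an even permutation.

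Consider the exterior product of the vectors $(n^{-1/2}e^{2\pi ipy/n})_y$, $|p|<N/2$. By the Vandermonde formula, its coordinate at $\omega=\{y_1<\dots<y_N\}\subset[0,n)$ equals, up to a constant factor of modulus one,
\begin{align*}
\Psi(\omega):=n^{-N/2}\prod_{r<r'}2\sin\frac{\pi(y_{r'}-y_r)}n>0.
\end{align*}
So $\Psi^2$ is the law of the determinantal process with kernel $\mathsf K$. The set of frequencies is symmetric, and hence $A_k\Psi=A_k^\top\Psi=\lambda_k\Psi$, where
\begin{align*}
\sum_{k=0}^N\lambda_ks^k=\prod_{|p|<N/2}\big(1+se^{2\pi ip/n}\big).
\end{align*}
The $\lambda_k$ are positive, since $A_k$ is nonnegative and nonzero. It follows that
\begin{align*}
P_k(\omega,\omega'):=\frac{A_k(\omega,\omega')\Psi(\omega')}{\lambda_k\Psi(\omega)}
\end{align*}
is a Markov kernel preserving $\Psi^2$.

Put $f(\theta):=\log\sum_k\lambda_ke^{\theta k}$. Then $f'(0)=N/2$ and
\begin{align*}
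f''(\theta)=\sum_{|p|<N/2}{\rm Re}\,\frac1{2+2\cosh(\theta+2\pi ip/n)}.
\end{align*}
As $|2\pi p/n|\leq3\pi/4$, every term lies in $[1/4,2]$ for $\theta=0$. It therefore lies in $[1/5,3]$ for $|\theta|\leq\theta_0$, with an absolute constant $\theta_0>0$. Since $|an-N/2|\leq2\delta n$, for small $\delta$ there is $\theta$ with $|\theta|\leq\theta_0/2$ and $f'(\theta)=an$.

Now sample the $k_j$ independently with probabilities $\lambda_ke^{\theta k-f(\theta)}$. Independently, sample $\omega_{-2\ell}$ from $\Psi^2$, and then $\omega_{j+1}$ from $P_{k_j}(\omega_j,\cdot)$. The condition $m_{-2\ell}\in[0,1)$ fixes the additive constant in $g$. Properties (b) and (c) are clear. Property (a) follows from the formula $\mu(g)=\Psi(\omega_{-2\ell})\Psi(\omega_{2\ell})\exp(\theta\sum_jk_j-4\ell f(\theta))$.
\end{proof}

We call an event {\it negligible} if, for every fixed $K$, its probability is at most $e^{-Ku^2}$ for all large $\ell$, uniformly in $u$ and $\pi$. A union of polynomially many such events is negligible. {\it A run} of a subset of $\Z/n\Z$ is a maximal arc contained in it. Let $Y$ be the sum of the fourth powers of the lengths of all runs of all the sets $\omega_j$. We also put
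\begin{align*}
w:=\lfloor\ell/\log\ell\rfloor,\qquad y_i:=in/q\quad(1\leq i\leq q),\qquad\chi_j:=24u\min\{1,2-|j|/\ell\}.
\end{align*}

\begin{lemma}\label{static} There are constants $C_1$ and $C_2$ such that the following holds under $\mu$.

(a) The three events below are negligible:
\begin{align*}
Y>C_1\ell n,\qquad\max_{|j|\leq w}|m_j-m_0|>u,\qquad\Big|\frac1q\sum_{i=1}^q\hat g(0,y_i)-m_0\Big|>u.
\end{align*}

(b) Given $(k_j)$, we have $\max_{j,y}|\hat g(j,y)-m_j|\leq u$ with probability at least $1-e^{-u/2}$. Moreover, $\mu(\max|\hat g|>2u)\leq2e^{-u/2}$.

(c) The event $\mathcal B:=\{|m_j-m_{-2\ell}-\chi_j|\leq u-1\ \text{for all}\ j\}$ satisfies $\mu(\mathcal B)\geq e^{-C_2u^2}$.
\end{lemma}

\begin{proof}
{\bf Step 1. Column means.} Lemma \ref{measure} (b) and Chernoff's bound give
\begin{align}\label{walk}
\mu(|m_j-m_{j'}|\geq z)\leq2\exp\big(-c\min\{z^2n/|j-j'|,\,zn\}\big).
\end{align}
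Since $n/w\to\infty$, the second event in (a) is negligible.

For (c), tilt the law of $k_j$ by $e^{\eta_jk}$, where $\varphi'(\eta_j)=an+n(\chi_{j+1}-\chi_j)$. Then $|\eta_j|\leq Cu/\ell$. Under the tilted measure $\nu$, the sequence $m_j-m_{-2\ell}-\chi_j$ is a centred random walk of bounded total variance. So $\nu(\mathcal B)\geq1/2$ by Kolmogorov's inequality. The relative entropy of $\nu$ satisfies $H(\nu|\mu)\leq Cn\sum_j\eta_j^2\leq Cu^2$. It remains to use the entropy inequality $\nu(\mathcal B)\log(1/\mu(\mathcal B))\leq H(\nu|\mu)+\log2$.

{\bf Step 2. Fluctuations inside a column.} Condition on $(k_j)$, and let $U$ be a union of at most $r$ arcs. For a determinantal process with a Hermitian kernel, $|\omega_j\cap U|$ is distributed as a sum of independent Bernoulli variables \cite[Th. 7]{HKPV}. Its mean is $\rho|U|$. As $|\mathsf K(y,y+s)|\leq1/(2|s|)$ for $0<|s|\leq n/2$, its variance is
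\begin{align*}
\sum_{y\in U,\ y'\notin U}|\mathsf K(y,y')|^2\leq\sum_{0<|s|\leq n/2}\frac{r|s|}{4s^2}\leq Cr\log n.
\end{align*}
Since $u/\log n\to\infty$, Bernstein's inequality yields
\begin{align}\label{bern}
\mu\Big(\big||\omega_j\cap U|-\rho|U|\big|\geq ru\ \Big|\ (k_j)\Big)\leq2e^{-ru}.
\end{align}
Note that $\hat g(j,y)-\hat g(j,y+s)=|\omega_j\cap[y,y+s)|-\rho s$. Thus \eqref{bern} with $r=1$ proves the first claim in (b), and the second one follows with the help of \eqref{walk}.

Next, apply \eqref{bern} with $r=q$ to the sets $U=\bigcup_i[y_i,y_i+s)$, $0\leq s<n/q$, and average over $s$. This bounds the probability of the third event in (a) by $2ne^{-qu}$, which is negligible.

{\bf Step 3. Runs.} By Hadamard's inequality, $\mu(U\subset\omega_j)\leq\rho^{|U|}$ for every set $U$. If $M_r$ is the number of runs of $\omega_j$ of length at least $r$, we obtain $\mu(M_r\geq i)\leq\binom ni\rho^{ri}\leq(en\rho^r/i)^i$. So, for a suitable constant $C'$,
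\begin{align*}
\mu(M_r\geq C'nr^{-5})\leq e^{-nr^{-5}},\qquad\mu(M_r\geq1)\leq n\rho^r.
\end{align*}
Use the first bound for $r<n^{1/6}$ and the second for $r\geq n^{1/6}$. Outside an event of probability $e^{-cn^{1/6}}$, the contribution of $\omega_j$ to $Y$ is at most $\sum_r4r^3M_r\leq8C'n$. As $u^2\leq\ell^{1/10}$, the exceptional event is negligible.
\end{proof}

We now estimate the rate at which a bump disappears. Write $\P_\mu$ for the law of the stationary cylinder dynamics $(g_t)$, and put
\begin{align*}
W:=m_0-\frac{m_{-2\ell}+m_{2\ell}}2,\qquad\mathcal H:=\{g:\ W\geq u,\ Y\leq C_1\ell n\}.
\end{align*}

\begin{lemma}\label{exit} For every $T>0$, we have $\P_\mu(g_t\in\mathcal H\ \text{for all}\ t\leq T)\leq\exp(-cu^2T/\ell^2)$.
\end{lemma}

\begin{proof}
{\bf Step 1. The available cubes of a column.} Fix $|j|<2\ell$ and all the columns except the $j$th. The constraints on this column are $g(j,y)\leq g(j,y+1)+1$ and $g_-(y)\leq g(j,y)\leq g_+(y)$, where
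\begin{align*}
g_-(y):=\max\{g(j-1,y),g(j+1,y+1)\},\qquad g_+(y):=\min\{g(j-1,y-1),g(j+1,y)\}.
\end{align*}
By \eqref{surf}, $g_+(y)-g_-(y)\in\{0,1\}$. Call $y$ {\it free} if this difference is $1$. In that case the two numbers in the maximum coincide, and so do the two numbers in the minimum. In particular, $y\in\omega_{j+1}$.

It follows that $g_-(y)=g_+(y+1)$ whenever $y$ or $y+1$ is free. The constraint between $y$ and $y+1$ then reads
\begin{align*}
\big(g(j,y)-g_-(y)\big)+\big(g_+(y+1)-g(j,y+1)\big)\leq1.
\end{align*}
It is void unless both points are free. If they are, it says that $g(j,\cdot)-g_-$ does not decrease from $y$ to $y+1$. Thus a run of $r$ free points has $r+1$ states, indexed by the number $i\in\{0,\dots,r\}$ of points at their upper value. Different runs do not interact, and the dynamics changes $i$ by $\pm1$ at rate $1/2$.

Finally, $g_-(y)+g_+(y+1)=g(j-1,y)+g(j+1,y+1)$. Summing over a period gives
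\begin{align}\label{lap}
n(2m_j-m_{j-1}-m_{j+1})=\sum_{y=1}^n\big(2g(j,y)-g_-(y)-g_+(y)\big)=\sum_{\text{free runs}}(2i-r).
\end{align}

{\bf Step 2. Summation by parts.} For any numbers $f_0,\dots,f_r$,
\begin{align}\label{parts}
\sum_{i=0}^r(2i-r)f_i^2=\sum_{i=0}^{r-1}(i+1)(r-i)\big(f_{i+1}^2-f_i^2\big),
\end{align}
and here $(i+1)(r-i)\leq r^2$. Also, $W=\sum_{|j|<2\ell}(\ell-|j|/2)(2m_j-m_{j-1}-m_{j+1})$.

Let $\sum'$ denote summation over the pairs $(g,g')$ in which $g'$ arises from $g$ by one up-move. For such a pair, let $r$ be the length of the free run in which the move takes place. The Dirichlet form of the dynamics is $\mathcal E(f)=\frac12\sum'\mu(g)(f(g')-f(g))^2$. By \eqref{lap}, \eqref{parts} and Lemma \ref{measure} (a), every real function $f$ satisfies
\begin{align*}
n\,\E_\mu[Wf^2]\leq\ell\,{\sum}'\mu(g)\,r^2\,|f(g')^2-f(g)^2|\leq\ell\sqrt{2\mathcal E(f)}\,\sqrt{4\,\E_\mu[Yf^2]}.
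\end{align*}
In the last step we used the Cauchy--Schwarz inequality and two facts. A surface has at most two moves in each free run, and the free runs of column $j$ are disjoint arcs contained in $\omega_{j+1}$.

If $f$ vanishes outside $\mathcal H$ and $\E_\mu f^2=1$, we get $un\leq\ell\,(8C_1\ell n\,\mathcal E(f))^{1/2}$. Hence $\mathcal E(f)\geq u^2/(2C_1\ell^2)$. This bounds from below the lowest eigenvalue of the dynamics killed on leaving $\mathcal H$, and the lemma follows from the spectral theorem.
\end{proof}

Lemma \ref{exit} concerns an average height at a random time. To prove Proposition \ref{local}, we have to turn it into a statement about one point at a fixed time.

\begin{proof}[Proof of Proposition \ref{local}.]
Choose $C_0$ so that, for $T:=C_0\ell^2$, the bound in Lemma \ref{exit} is at most $e^{-(C_2+3)u^2}$.

{\bf Step 1. Regularity of the stationary trajectory.} The clocks of the cylinder ring at a total rate of at most $4\ell n$, and a uniformly chosen ring preserves $\mu$. So, for every set $\mathcal S$ of surfaces,
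\begin{align}\label{visit}
\P_\mu(g_t\in\mathcal S\ \text{for some}\ t\leq T)\leq(1+4\ell nT)\,\mu(\mathcal S).
\end{align}
Hence, outside a negligible event, none of the three events of Lemma \ref{static} (a) occurs up to time $T$.

Put $\bar m:=(2w+1)^{-1}\sum_{|j|\leq w}m_j$ and $\Theta:=\ell^2/\log^2\ell$. Let $\mathcal T$ be the set of multiples of $\Theta$ in $[0,T]$. Apply Lemma \ref{speed} on a time interval of length $\Theta$, with $G:=(2w+1)n$, $F:=G\bar m$ and $z:=uG$. We have $z^2/(8\Theta G)\geq cu^2\log\ell$. So, outside a negligible event, $\bar m$ stays within $u$ of its value at time $s$ throughout $[s,s+\Theta]$, for every $s\in\mathcal T$.

{\bf Step 2. One of a few points is low.} Suppose that $g_0\in\mathcal B$, that the negligible events of Step 1 do not occur, and that the trajectory leaves $\mathcal H$ at a time $\sigma\leq T$ (possibly $\sigma=0$). Then $W<u$ at time $\sigma$. The end columns are frozen and satisfy $|m_{\pm2\ell}|\leq u$, so at that time $m_0\leq2u$ and $\bar m\leq3u$. At the last time $s\in\mathcal T$ with $s\leq\sigma$, we therefore have $\bar m\leq4u$, $m_0\leq5u$ and $q^{-1}\sum_i\hat g_s(0,y_i)\leq6u$. Thus the event
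\begin{align*}
\mathcal A:=\big\{\hat g_s(0,y_i)>6u\ \text{for all}\ s\in\mathcal T\ \text{and}\ 1\leq i\leq q\big\}
\end{align*}
fails. By Lemma \ref{static} (c) and the choice of $C_0$, we conclude that $\P_\mu(\mathcal A\,|\,g_0\in\mathcal B)\leq e^{-2u^2}$.

The event $\mathcal B$ depends only on $(k_j)$. Hence Lemma \ref{static} (b) and Markov's inequality provide a deterministic initial surface $g_0$ for which
\begin{align}\label{start}
\max_{j,y}|\hat g_0(j,y)-\chi_j|\leq2u\qquad\text{and}\qquad\P_{g_0}(\mathcal A)\leq e^{-u^2}.
\end{align}
From now on the cylinder dynamics starts from this surface.

{\bf Step 3. A fixed point is low.} We use the square-root trick from percolation theory. By monotonicity, each event $\{\hat g_s(0,y_i)>6u\}$ is increasing in the set of up-rings and decreasing in the set of down-rings. By the Harris inequality for Poisson processes \cite[Th. 20.4]{LP}, the probability of an intersection of such events is at least the product of their probabilities. The event $\mathcal A$ is an intersection of $q|\mathcal T|\leq u^{4/3}$ of them. So, by \eqref{start}, there are deterministic $t^*\in\mathcal T$ and $y^*$ with
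\begin{align}\label{low}
\P_{g_0}\big(\hat g_{t^*}(0,y^*)>6u\big)\leq\exp(-u^{2/3}).
\end{align}

{\bf Step 4. The surface does not sink too far.} Let $(g'_t)$ be a stationary cylinder dynamics driven by the same clocks. If $\max|\hat g'_t|\leq2u$ for all $t\leq T$, then $g'_0-\lceil4u\rceil\leq g_0$ by \eqref{start}, and this order persists. Therefore \eqref{visit} and Lemma \ref{static} (b) give
\begin{align}\label{floor}
\P_{g_0}\big(\hat g_t\geq-6u-1\ \text{everywhere for all}\ t\leq T\big)\geq1-e^{-u/3}.
\end{align}

{\bf Step 5. Comparison with the planar dynamics.} After translations in space and time, we may assume that $v_0=(0,y^*)$ and $t=0$. Since $|b-\rho|\ell\leq1/4$, we may also add an integer to both $h$ and $\pi$ so that
\begin{align*}
-2\leq\pi(j,y)-(aj-\rho y+22u)\leq0\qquad\text{on}\ \square.
\end{align*}
As $n>2\ell$, the square $\square$ embeds in the cylinder. We let $g$ use the clocks of $h$ there.

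Suppose that the first two events in the proposition occur, together with the event in \eqref{floor}. On $\square$ we have $\chi_j=24u$, so \eqref{start} gives $g_0\geq\pi\geq h_0$. On $\partial\square$, we have $g_s\geq\pi-28u-1\geq h_s$ for all $s\leq t^*$. By monotonicity, $h_{t^*}\leq g_{t^*}$ on $\square$. Outside the event in \eqref{low}, this yields
\begin{align*}
h_{t^*}(v_0)\leq\pi(v_0)-16u+2\leq\pi(v_0)-15u.
\end{align*}
It remains to note that $\exp(-u^{2/3})+e^{-u/3}\leq e^{-\sqrt u}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{three}.]
{\bf Step 1. Reduction to an octant.} Translate the droplet to $[-2L,0]^3$. By monotonicity, we may enlarge it to the octant $\{x:x_1,x_2,x_3\leq0\}$, which is $D(h_0)$ for $h_0(j,y):=\min\{0,-y,j-y\}$. If $h_t(0,0)<-2L$, then the lower set $D(h_t)$ misses the whole cube. So it suffices to obtain this inequality at some deterministic time $t\leq CL^2$.

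No point outside the octant can ever be added, so $h_t\leq h_0$. For $v=(j,y)$ with Euclidean norm $|v|$, it follows that
\begin{align}\label{cone}
h_t(v)-\frac{j-2y}3\leq-\frac13\max\{j-2y,\,j+y,\,y-2j\}\leq-\frac{|v|}5.
\end{align}

{\bf Step 2. A descending paraboloid.} Put
\begin{align*}
R:=\frac{60L}\delta,\qquad\ell:=\lceil L^{0.51}\rceil,\qquad u:=\frac{\ell^2}{60R},\qquad\psi_k(v):=\frac{j-2y}3-\frac{|v|^2}{2R}-14uk.
\end{align*}
Then $u$ is of order $L^{0.02}$, so Proposition \ref{local} applies for large $L$. Let $k_1:=\lfloor L/(7u)\rfloor+1$, so that $2L<14uk_1\leq3L$, and let $J:=\lceil C_0\ell^2\rceil$. For $0\leq k\leq k_1$, consider the event
\begin{align*}
\mathcal D_k:=\big\{h_t(v)\leq\psi_k(v)\ \text{for all}\ |v|\leq\delta R\ \text{and}\ t\in[kJ,k_1J]\big\}.
\end{align*}
For $|v|\leq\delta R$, we have $|v|/5\geq|v|^2/(2R)+|v|/10$. By \eqref{cone}, the event $\mathcal D_0$ always holds. Moreover, the inequality in $\mathcal D_k$ is automatic when $|v|\geq\delta R/2$, since then $|v|/10\geq3L$.

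{\bf Step 3. Lowering the paraboloid.} Fix $k<k_1$, a point $v_0$ with $|v_0|<\delta R/2$, and an integer $t\in[(k+1)J,k_1J]$. Let $\pi$ be the tangent plane to $\psi_k$ at $v_0$. Its gradient is admissible in Proposition \ref{local}, and $\psi_k(v)=\pi(v)-|v-v_0|^2/(2R)$. On $\mathcal D_k$, throughout $[t-t^*,t]$, we thus have $h\leq\pi$ on $\square$ and $h\leq\pi-30u$ on $\partial\square$. By the proposition,
\begin{align*}
\P\big(\mathcal D_k\cap\{h_t(v_0)>\psi_k(v_0)-15u\}\big)\leq e^{-\sqrt u}.
\end{align*}
The up-clock at $v_0$ rings more than $u$ times in $[t,t+1]$ with probability at most $e^{-u}$. Summing over $v_0$ and $t$, we get $\P(\mathcal D_k\setminus\mathcal D_{k+1})\leq L^Ce^{-\sqrt u}$.

Consequently, $\mathcal D_{k_1}$ fails with probability at most $\exp(-cL^{1/100})$. On this event we have $h_{k_1J}(0,0)\leq-14uk_1<-2L$, while $k_1J\leq CL\ell^2/u\leq CL^2$.
\end{proof}

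\section{Droplets in arbitrary dimension}\label{secd}

Let $Q\subset\Z^d$ be a box. {\it The corner process} $(D_t)$ in $Q$ takes values in the lower sets of $Q$, starts from $Q$, and uses the clocks and coins of the Ising model. At a ring at $x\in Q$, it removes $x$ if the coin shows plus and adds $x$ if it shows minus, provided that the result is a lower set. The next lemma is where we use the two counts from \cite{O}, in a form adapted to boxes with unequal sides.

\begin{lemma}\label{box} Let $Q$ have sides $N_1\geq\dots\geq N_d$, and put $G:=|Q|/N_1$. Then, for $T\geq N_1$ and $0<\gamma\leq1$,
\begin{align*}
\P\big(|Q\setminus D_t|\geq\gamma|Q|\ \text{for some}\ t\leq T\big)\leq11\,TG\exp\bigg(G\Big(\log\frac{2eN_1}{N_2}-\frac{\gamma^2N_1^2}{8T}\Big)\bigg).
\end{align*}
\end{lemma}

\begin{proof}
Each of the $G$ lines parallel to the longest side contains at most one available cube and at most one cube that can be added. So the total jump rate is at most $G$. Next, cut $Q$ into $G/N_2$ slices of size $N_1\times N_2$. A lower set of $Q$ induces a lower set in every slice, so the number of states is at most
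\begin{align*}
\binom{N_1+N_2}{N_2}^{G/N_2}\leq\Big(\frac{2eN_1}{N_2}\Big)^G.
\end{align*}
The uniform measure is reversible, and starting from $Q$ instead of it multiplies probabilities by at most the number of states. Now apply Lemma \ref{speed} with $F(D):=|D|$ and $z:=\gamma GN_1$.
\end{proof}

The droplet cannot be treated as a union of independent corners up to time $cL^2$, because the corners meet along its edges. Instead, we show that it keeps containing a shrinking $\ell^4$-ball. This ball is flat enough near the coordinate hyperplanes to absorb the logarithm in Lemma \ref{box}.

\begin{proof}[Proof of Theorem \ref{all}.]
{\bf Step 1. The first violation.} Let $A=A(d)\geq256d$ be a large constant, and put
\begin{align*}
\Phi(x):=\sum_{i=1}^dx_i^4,\qquad E_k:=\{x\in\Z^d:\ \Phi(x)\leq L^4/2-AL^2k\},\qquad k_1:=\Big\lfloor\frac{L^2}{2A}\Big\rfloor.
\end{align*}
Then $0\in E_k\subset\Lambda_L$ for $0\leq k\leq k_1$. Let $\sigma$ be the first time $t$ at which some spin in $E_{\lceil t\rceil}$ is plus. It suffices to prove that $\P(\sigma\leq k_1)\leq e^{-c\sqrt L}$.

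If $\sigma\leq k_1$, then at time $\sigma$ a site $x\in E_k$ turns plus, where $k=\lceil\sigma\rceil$. All spins in $E_k$ are minus during $[0,\sigma)$, and all spins in $E_{k'}$ are minus at time $k'$ for each $0\leq k'<k$. There are polynomially many pairs $(x,k)$, so we fix one and bound the probability that it is the violating pair. By symmetry, we may assume that all $x_i\geq0$. Put $m:=\min_ix_i$ and $s:=\lceil\sqrt L\rceil$.

{\bf Step 2. The case $m\leq s$.} Let $B:=\prod_i[-y_i,y_i]$, where $y_i:=\max\{x_i,2s\}$. On $B$ we have $\Phi\leq\Phi(x)+16ds^4\leq\Phi(x)+AL^2$. So $B\subset E_{k-1}$, and all its spins are minus at time $k-1$.

A site of $B$ other than a vertex has at least $d+1$ neighbours in $B$. It can therefore turn plus only after one of them has. Going backwards from $x$, we find a self-avoiding path from a vertex of $B$ to $x$ whose clocks ring in order during $[k-1,k]$. This path has at least $s$ steps. The probability that such a path exists is at most $\sum_{r\geq s}(2d)^r/r!\leq e^{-s}$.

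{\bf Step 3. A box around $x$ in the case $m>s$.} Put
\begin{align*}
K:=8d,\qquad\eta:=\frac1{16d},\qquad n_i:=\Big\lceil\frac{\eta m^4}{x_i^3}\Big\rceil,\qquad Q:=\prod_{i=1}^d[x_i-Kn_i+1,\ x_i+n_i-1].
\end{align*}
We have $n_i-1\leq\eta m\leq\eta x_i$, and so $Kn_i\leq x_i$ for large $L$. Since $x_i\leq2^{-1/4}L$, it also follows that $Q\subset\Lambda_L$. Furthermore,
\begin{align}\label{quartic}
(x_i+n_i-1)^4\leq x_i^4+8\eta m^4,\qquad(x_i-Kn_i)^4\leq x_i^4-K\eta m^4.
\end{align}
The first inequality gives $\Phi\leq\Phi(x)+m^4/2$ on $Q$. Hence all spins of $Q$ are minus at time $t_0:=\max\{k-r,0\}$, where $r:=\lceil m^4/(2AL^2)\rceil$.

Call {\it the base} of $Q$ the set of points $z-e_i\notin Q$ with $z\in Q$. The two inequalities in \eqref{quartic} together give $\Phi\leq\Phi(x)$ on the base. Its spins are therefore minus during $[0,\sigma)$.

{\bf Step 4. Comparison with the corner process.} Start the corner process in $Q$ at time $t_0$. We claim that all spins in $D_t$ are minus for $t\in[t_0,\sigma]$, and argue by induction over the rings.

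Suppose that the clock at $z$ rings and that $z\in D_t$ afterwards. The $d$ lower neighbours of $z$ lie in the current lower set or in the base, so they are minus. If the coin shows minus, then $z$ takes the minus spin. If it shows plus, then $z$ already belonged to the lower set and was not available. In this case $z$ has a further minus neighbour, and again takes the minus spin. This proves the claim.

Since $x$ is plus at time $\sigma$, the lower set $D_\sigma$ misses $\prod_i[x_i,x_i+n_i-1]$. Thus $|Q\setminus D_\sigma|\geq\gamma|Q|$, where $\gamma:=(K+1)^{-d}$. Note also that $\sigma-t_0\leq r$.

{\bf Step 5. The probability estimate.} The sides of $Q$ are $(K+1)n_i-1$. In the notation of Lemma \ref{box}, for large $L$,
\begin{align*}
\eta m\leq N_1\leq m,\qquad G\geq N_2\geq\max\{1,\eta m^4/L^3\}.
\end{align*}
Take $T:=\max\{r,N_1\}$, so that $T\leq\max\{m^4/(AL^2),N_1\}$. With $H:=\min\{m,A(L/m)^2\}$, we get
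\begin{align*}
\frac{N_1^2}T\geq\eta^2H,\qquad\log\frac{2eN_1}{N_2}\leq\log\Big(\frac{2e}\eta\Big(\frac Lm\Big)^3\Big)\leq\frac{\gamma^2\eta^2H}{16}.
\end{align*}
The last inequality holds for all $m\in[\sqrt L,L]$, if first $A$ and then $L$ are large enough. By Lemma \ref{box}, the pair $(x,k)$ is the violating one with probability at most $11\,TG\exp(-\gamma^2\eta^2GH/16)$.

Finally, $Gm\geq\sqrt L$ and
\begin{align*}
G\Big(\frac Lm\Big)^2\geq\max\Big\{\frac{L^2}{m^2},\frac{\eta m^2}L\Big\}\geq\sqrt{\eta L},
\end{align*}
so $GH\geq c\sqrt L$. Summing over all pairs $(x,k)$ proves Theorem \ref{all}. The case $d=3$ completes the proof of Theorem \ref{three}.
\end{proof}

\end{document}
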